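# Scalar curvature, filling radius and the length of a shortest closed geodesic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two upper bounds for the length $l(M^n)$ of a shortest closed geodesic on a closed Riemannian manifold of any dimension. The first is that $l(M^n)\le c(n)$ whenever $\mathrm{Scal}\ge 1$ and $\mathrm{Ric}\ge 0$, or only $\mathrm{Ric}\ge-\varepsilon(n)$. This confirms a conjecture of Gromov for these manifolds, with no assumption on volume, diameter, fundamental group or spin structure. The second is curvature-free: if $M^n$ is oriented, then $l(M^n)\le c(n)F(7\,FillRad\,M^n)$, where $F(r)$ is the length needed to contract based loops of length at most $r$.

## 1. Introduction.

Let $l(M^n)$ be the length of a shortest non-constant closed geodesic on a closed Riemannian manifold $M^n$. A question of M. Gromov ([G], p. 135) asks for a bound on $l(M^n)$ in terms of the volume. A. Nabutovsky and R. Rotman ([NR1]) proved such a bound for the length of a shortest stationary 1-cycle, by first bounding it by the filling radius. However, a stationary 1-cycle need not contain a closed geodesic.

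The same difficulty arises in Gromov's conjecture that $\mathrm{Scal}\ge1$ implies $l(M^n)\le c(n)$. The recent preprint [O1] bounds the filling radius of such manifolds, and so provides short stationary 1-cycles. For closed geodesics the conjecture was proved in dimension three by Y. Liokumovich, D. Maximo and R. Rotman ([LMR]). In higher dimensions it was known when the Ricci curvature is bounded below by a positive constant ([R], [Ra]), which also bounds the diameter. Our main result replaces that constant by zero.

**Theorem 1.** *For every $n\ge2$ there are $\varepsilon(n)>0$ and $c(n)$ such that every closed Riemannian manifold $M^n$ with $\mathrm{Scal}\ge1$ and $\mathrm{Ric}\ge-\varepsilon(n)$ satisfies $l(M^n)\le c(n)$. In particular, if $\mathrm{Ric}\ge0$, then*
$$l(M^n)^2\cdot\min\mathrm{Scal}\le c(n)^2 .$$

These manifolds can have arbitrarily large diameter and can be arbitrarily collapsed. (Gromov's conjecture on their volume growth was settled recently, see [A], [KZ].) The second theorem requires two definitions.

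**Definition 1** ([G]). Embed an oriented $M^n$ in $L^\infty(M^n)$ by its distance functions. The *filling radius* $FillRad\,M^n$ is the infimum of those $r$ for which the integral fundamental class vanishes in the $r$-neighborhood of $M^n$.

**Definition 2.** The *filling length* $F(r)\in[r,\infty]$ is the infimum of those $s$ for which every loop of length at most $r$ can be contracted, with its base point fixed, through loops of length less than $s$.

**Theorem A** ([G]). $FillRad\,M^n\le c(n)\,vol(M^n)^{1/n}$.

**Theorem 2.** *Every closed oriented Riemannian manifold satisfies*
$$l(M^n)\le c(n)\,F(7\,FillRad\,M^n).$$
*Consequently, every closed Riemannian manifold contains either a closed geodesic of length at most $c(n)\,vol(M^n)^{1/n}$, or a non-constant geodesic loop of at most that length which locally minimizes length among loops with the same base point.*

Bounds for $l(M^n)$ by the diameter and the depth of loops were found in [NR2], and a volume bound for a shortest geodesic loop in [S]. The diameter does not appear in Theorem 2.

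**Remark.** We do not settle either of Gromov's problems in full: Theorem 1 retains a hypothesis on the Ricci curvature, and Theorem 2 retains $F$. Theorem 1 does not follow from Theorem 2, since $F$ is not uniformly bounded on products of a unit sphere with long thin convex surfaces.

As in [NR1], we argue by obstruction to an extension. There a filling of $M^n$ is mapped back to $M^n$ one skeleton at a time, and each step may be obstructed by a net. In Section 3 we show that only the 2-skeleton has to be mapped. The higher skeleta are handled by Goodwillie's theorem on free loop spaces, and the only obstruction is then a closed geodesic. U. Frauenfelder and A. Pajitnov ([FP]) applied Goodwillie's theorem to $M^n$ itself to prove that certain symplectic capacities are finite. We apply it to finitely many universal complexes, which makes the bounds uniform.

For Theorem 1 we also construct local covers that unwrap all short loops which cannot be contracted cheaply (Section 4). If there is no short closed geodesic, the fundamental class survives in the nerve of these covers (Section 5). Thus $M^n$ behaves like an essential manifold, although it may be simply connected, so that results on fundamental groups such as [O2] do not apply. In Section 6 we obtain a contradiction from a Dirac operator. Its coefficient bundle is a finite-dimensional relative of the Bott element of [HKT], as used by G. Yu ([Yu]), and the last step follows the relative index method of [GL].

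## 2. Basic definitions.

Throughout, $M=M^n$ is closed and connected. The letters $c,C$ denote constants depending only on $n$, which may change from line to line.

**2.1. Paths.** We write $|\gamma|$ for the length of a path, $\bar\gamma$ for its reverse, $\alpha\beta$ for $\alpha$ followed by $\beta$, and $1$ for a constant loop. We write $\alpha\sim_s\beta$ if $\alpha$ and $\beta$ are homotopic with fixed endpoints through paths of length less than $s$. In that case $\gamma\alpha\delta\sim_{s+|\gamma|+|\delta|}\gamma\beta\delta$.

A subpath $\gamma\bar\gamma$ can be cancelled, and a loop shorter than the injectivity radius can be contracted, without increase of length. As usual, homotopies can be taken to consist of broken geodesics of constant speed. Length and parallel transport then vary continuously.

**2.2. Loop spaces.** For a compact metric space $K$, let $\Lambda K$ be the space of continuous maps $\mathbb R/\mathbb Z\to K$ with the uniform topology. Let $\Lambda_LK$ be the subspace of $L$-Lipschitz loops. The circle acts on both by rotation.

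For a space $Z$ with a circle action, let $C_*(Z)$ be its normalized rational singular chains, and let $B:C_j(Z)\to C_{j+1}(Z)$ sweep a chain around the action. The *periodic complex* is
$$\hat C_j(Z)=\prod_{i\in\mathbb Z}C_{j+2i}(Z),\qquad\text{with differential }\partial+B .$$
Discarding from $\hat C_j$ the components of dimension greater than $j$ gives a quotient complex, which computes the equivariant homology $H^{S^1}_*(Z;\mathbb Q)$.

**Theorem B** (Goodwillie, [Go], Section V.3; see also [FP]). *If $K$ is a simply connected finite complex, then the map from $K$ to a point induces a quasi-isomorphism $\hat C_*(\Lambda K)\to\hat C_*(\mathrm{pt})$.*

If $l(M)>2L$, then smoothing followed by the gradient flow of the energy retracts $\Lambda_LM$ equivariantly to the constant loops (see [K]). Hence

$$l(M)>2L\quad\Longrightarrow\quad H_n(M;\mathbb Q)\to H_n^{S^1}(\Lambda_LM;\mathbb Q)\ \text{ is injective.}\tag{1}$$

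## 3. An extension lemma for families of loops.

**Proposition 3.** *Let $M$ be oriented, and let $X$ be a $\Delta$-complex containing a triangulation of $M$ as a subcomplex. Assume that the simplices of this triangulation are $s$-Lipschitz images of standard simplices. Assume also that the identity of $M$ extends to a map $f:M\cup X^{(1)}\to M$ which takes every edge to a path of length less than $s$, and the boundary of every 2-simplex to a loop $w\sim_s1$.*

*If $l(M)>c(n)s$, then $[M]\ne0$ in $H_n(X;\mathbb Q)$.*

**3.1. Models.** A *type* is a standard simplex $\Delta^j$, $j\le n+1$, together with a subcomplex of it. Its *model* $K$ is the union of that subcomplex and the 2-skeleton of $\Delta^j$. There are finitely many types, and all models are simply connected. The type of a simplex of $X$ records which of its faces lie in $M$. Call a 2-face of a model *free* if it is not in the given subcomplex. A free face is a maximal cell of $K$.

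In the interior of the standard triangle fix a small closed square $Q$ and a slightly larger open square $O$. Call the direction of the bottom side of $Q$ horizontal. Fix a horizontal vector field, compactly supported in the interior of the triangle, whose flow $\Phi_t$ satisfies $\Phi_1(\bar O)\cap\bar O=\emptyset$. Copy these data to every free face of every model, and extend $\Phi_t$ by the identity.

A Lipschitz loop in $K$ is *admissible* if it moves horizontally whenever it is in a copy of $O$. Let $\mathcal C_*(K)\subset C_*(\Lambda K)$ be the union, over all $L$, of the chain complexes of the spaces of admissible $L$-Lipschitz loops. It is invariant under $B$.

**Lemma 4.** *The inclusion $\mathcal C_*(K)\subset C_*(\Lambda K)$ is a quasi-isomorphism.*

**Proof.** The polyhedron $K$ is a Lipschitz neighborhood retract of a Euclidean space. Mollification therefore shows that $\bigcup_LC_*(\Lambda_LK)\subset C_*(\Lambda K)$ is a quasi-isomorphism. It remains to deform each $\Lambda_LK$, inside some $\Lambda_{L'}K$, into the admissible loops, so that admissible loops stay admissible.

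Let $O$ now denote the union of the open squares. Choose a continuous $\eta:K\to[0,1]$ equal to $1$ near $\bar O$ and to $0$ near $\Phi_1^{-1}(\bar O)$. Divide the circle into $m$ equal intervals $[t_i,t_{i+1}]$. Take $m$ so large that the following holds for all $\gamma\in\Lambda_LK$: if $\gamma([t_i,t_{i+1}])$ meets $\bar O$ then $\eta(\gamma(t_i))=1$, and if it meets $\Phi_1^{-1}(\bar O)$ then $\eta(\gamma(t_i))=0$.

For $v\in[0,1]$ put $t_i'=t_i+v\,\eta(\gamma(t_i))/m$. Replace $\gamma|_{[t_i,t_{i+1}]}$ by four paths, each taking a quarter of the time:

1. the flow line from $\gamma(t_i)$ to $\Phi_1\gamma(t_i)$;
2. the path $\Phi_1\gamma|_{[t_i,t_i']}$;
3. the flow line back to $\gamma(t_i')$;
4. the path $\gamma|_{[t_i',t_{i+1}]}$.

The new loop is uniformly Lipschitz and depends continuously on $\gamma$ and $v$. The first and third paths are horizontal, and the second is constant or avoids $O$. So admissibility is preserved. For $v=1$ the fourth path is also constant or avoids $O$, so the new loop is always admissible. For $v=0$ it is a reparametrization of $\gamma$ with horizontal whiskers, which can be retracted. QED.

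**3.2. Proof of Proposition 3.** Let $\hat{\mathcal C}_*(K)$ be the periodic complex formed from $\mathcal C_*(K)$. The quotient $\hat C_*(\Lambda K)/\hat{\mathcal C}_*(K)$ is acyclic: by Lemma 4 one can solve for a primitive of a cycle one component at a time, starting in the lowest dimension. By Theorem B, the kernel of $\hat{\mathcal C}_*(K)\to\hat C_*(\mathrm{pt})$ is therefore acyclic.

For each type of dimension $j$ we choose $a\in\hat{\mathcal C}_j(K)$, lying in this kernel if $j>0$, such that
$$(\partial+B)a=\sum_i(-1)^ia_i ,$$
where $a_i$ is the chain chosen for the type of the $i$-th face. If $K$ is the whole simplex, let $a$ be that simplex, regarded as a family of constant loops. Otherwise $j\ge3$. By induction the right-hand side is a cycle in the kernel, so $a$ exists.

Now discard the components of each $a$ of dimension greater than $j$. Finitely many singular chains remain, so all their loops are admissible and $C(n)$-Lipschitz.

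Parametrize the edges of $X$ outside $M$ with constant speed, and extend $f$ over each 2-simplex outside $M$ as follows. On the closure of the complement of $Q$, use a fixed Lipschitz retraction to the boundary of the triangle. Choose it to wrap the bottom side of $Q$ once around the boundary and to send the other three sides to the base point. On $Q$ use the given contraction, whose loops become the images of the horizontal segments. The extension is continuous, locally $Cs$-Lipschitz off $Q$, and $Cs$-Lipschitz on horizontal lines.

Thus every simplex $\sigma$ of $X$ of dimension at most $n+1$ gives a map $f_\sigma:K\to M$, which takes admissible $C(n)$-Lipschitz loops into $\Lambda_{Cs}M$. Assign to $\sigma$ the image of the truncated chain $a$. This is a chain map from the $(n+1)$-skeleton of $X$ to the equivariant chains of $\Lambda_{Cs}M$. On $M$ it is the inclusion of the constant loops. If $[M]$ were zero in $X$, it would be zero in $H_n^{S^1}(\Lambda_{Cs}M;\mathbb Q)$, contrary to (1). QED.

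## 4. Local covers.

**Proposition 5.** *Assume that $\mathrm{Ric}\ge-(n-1)$, and let $p\in M$. There are a connected Riemannian manifold $T_p$, a local isometry $(T_p,o)\to(M,p)$ and an integer $m_p\ge1$ with the following properties, where $d(e)=\mathrm{dist}(o,e)$.*

*(a) Every path from $p$ of length less than $200$ lifts to a path from $o$. Moreover $d<200$ on $T_p$, and $\{d\le t\}$ is compact for $t<200$.*

*(b) If the lifts of two such paths $\gamma,\gamma'$ have the same endpoint, then $\gamma\sim_C\gamma'$.*

*(c) Every fibre of $T_p\to M$ has at most $Cm_p$ points.*

*(d) There is an open and closed set of pairs $(e,y)\in T_p\times_MT_p$, for which we say that $e$ sees $y$. If $e$ sees $y$, then $|d(e)-d(y)|\le6$. Every $e$ with $d(e)\le100$ sees at least $m_p$ points $y$ with $d(y)\le d(e)+2$.*

We would like to identify $\gamma$ and $\gamma'$ when $\gamma\bar\gamma'\sim_s1$. In general this relation is not transitive, because one loop has to wait while another is contracted. We shall find a value of $s$ for which it is transitive.

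**Proof.** We use induction on the scale.

**4.1. The induction statement.** The Bishop–Gromov inequality gives $N_0=N_0(n)$ such that, for $r\le1$, a closed ball of radius $2r$ is covered by $N_0$ closed balls of radius $r$ centered in it. This holds in any manifold with $\mathrm{Ric}\ge-(n-1)$ in which the concentric closed ball of radius $20r$ is compact. Put $N_1=(N_0+1)^{1000}$ and $C_0=1000(10N_1+11)$. For $r=1,\frac12,\frac14,\dots$ consider the following statement.

$(D_r)$ *From every point of $M$ there issue at most $N_0$ paths $g_i$, with $|g_i|\le2r$, such that every path $\gamma$ from this point with $|\gamma|\le2r$ satisfies $\gamma\sim_{C_0r}g_iu$ for some $i$ and some path $u$ with $|u|\le r$.*

It holds when $r$ is much smaller than the injectivity radius. Assume that it holds for $r$ and all smaller scales. Put $a=1000r$, $r_j=2^{-j}r$ and $a_j=2^{-j}a$. All loops below are based at $p$.

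**4.2. A finite list of loops.** Let $\gamma$ be a path from $p$ with $|\gamma|\le a$. Apply $(D_r)$ to its initial segment, set $g_i$ aside, and repeat with the remainder. Each step shortens the remainder by $r$ or reduces it to length at most $r$. After at most $1000$ steps we get $\gamma\sim_{C_0r+3a}gu$, where $|u|\le r$ and $g$ belongs to a list of at most $N_1$ paths.

Apply this to the reverses of loops, and choose one loop for each $g$ that occurs. We obtain at most $N_1$ loops $w_i$, with $|w_i|\le a$, such that every loop $w$ with $|w|\le a$ satisfies

$$w\sim_{C_0r+4a}v\,w_i\quad\text{for some $i$ and some loop $v$ with }|v|\le2r.\tag{2}$$

The same holds at each scale $r_j$, with loops $w_{ij}$.

**4.3. The choice of $s$.** Let $s_{ij}$ be the infimum of those $s$ for which $w_{ij}$ is $\sim_s$-equivalent to a loop of length at most $2r_j$. The intervals $[s_{ij}-2a_j,\,s_{ij}+2a_j]$ have total length at most $8N_1a$. Choose $s$ outside all of them with
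$$C_0r+10a\le s\le C_0r+(10+10N_1)a .$$
We claim that for every $j\ge0$

$$|w|\le a_j,\ \ w\sim_{s+a_j}1\quad\Longrightarrow\quad w\sim_{s-a_j}w'\ \text{ for some }w'\text{ with }|w'|\le4r_j.\tag{3}$$

Indeed, write $w\sim vw_{ij}$ as in (2). Then $w_{ij}\sim_{s+2a_j}\bar v$, so $s_{ij}\le s+2a_j$. By the choice of $s$, it follows that $s_{ij}<s-2a_j$. Shortening $w_{ij}$ at the level $s-2a_j$ gives (3).

Call $w$ *trivial* if $w\sim_s1$. *The product of two trivial loops of length at most $a$ is trivial.* To see this, use (3) with $j=0$ to shorten the first loop, and then the second, to length at most $4r\le a_1$. The total length stays below $s$, and the new loops are trivial. Repeat with $j=1,2,\dots$, until the product is shorter than the injectivity radius.

**4.4. The cover.** Consider the paths from $p$ of length less than $200r$. Identify two of them, $\gamma$ and $\gamma'$, if they have the same endpoint and $\gamma\bar\gamma'$ is trivial. By 4.3 this is an equivalence relation. Equivalent paths satisfy $\gamma\sim_{s+200r}\gamma'$. Let $T$ be the set of classes $[\gamma]$, and let $o=[1]$.

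Prolonging two paths by the same segment does not affect whether they are equivalent. Hence, as in the construction of the universal cover, $T$ is a Hausdorff manifold, the endpoint map is a local diffeomorphism, and paths from $p$ of length less than $200r$ lift. Pull back the metric. The exponential map at $o$ is defined on the ball of radius $200r$, so smaller closed balls about $o$ are compact by the Hopf–Rinow argument.

If $2r\le1$, cover the closed ball of radius $4r$ about $o$ by $N_0$ balls of radius $2r$. Since $s+200r\le2C_0r$ and $p$ is arbitrary, this proves $(D_{2r})$. The induction therefore reaches $r=1$. Let $T_p$ be the manifold $T$ for $r=1$, so that $a=1000$. Properties (a) and (b) hold.

**4.5. Properties (c) and (d).** Let $m_p$ be the number of classes $[v]$ of loops with $|v|\le2$. It is finite by (a).

Fix a point $[\gamma_0]$ of a fibre. For any $[\gamma]$ in that fibre, write $\gamma\bar\gamma_0\sim vw_i$ as in (2). If $\gamma$ and $\gamma'$ give the same index $i$ and classes $[v]=[v']$, then
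$$\gamma\bar\gamma'\sim_s vw_i\bar w_i\bar v'\sim_sv\bar v'\sim_s1 .$$
So the fibre has at most $N_1m_p$ points.

Say that $e$ sees $y$ if the component of $(e,y)$ in $T_p\times_MT_p$ contains a pair $(o,[v])$ with $|v|\le2$. If $|\gamma|\le100$, then $[\gamma]$ sees the $m_p$ distinct points $[v\gamma]$.

Suppose that $e=[\gamma]$ sees $y=[\gamma']$. The $\sim_{s+400}$-class of $\gamma'\bar\gamma$ is independent of the representatives and locally constant in $(e,y)$. Hence $\gamma'\bar\gamma\bar v\sim_{s+402}1$ for some $v$ with $|v|\le2$. By (3), $\gamma'\bar\gamma\bar v\sim_{s-a}v'$ with $|v'|\le4$. Thus $y=[v'v\gamma]$ whenever $|\gamma|<194$, and in every case $d(y)\le d(e)+6$. The same argument with $e$ and $y$ exchanged gives the opposite inequality. QED.

## 5. The nerve of the local covers.

In this section $M$ is oriented, $n$ is even, $\mathrm{Ric}\ge-(n-1)$, and $l(M)>2L$, where $L=L(n)$ is sufficiently large.

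Let $\mathcal E$ be the disjoint union of the $T_p$, where $p$ runs over a maximal 1-separated subset of $M$. Denote its fibre over $x$ by $\mathcal E_x$. For $e\in T_p$, let $\gamma_e$ be any path of length less than $200$ whose lift joins $o$ to $e$. Property (b) has the following consequence.

$(*)$ *For a suitable $C$, the $\sim_C$-class of $\gamma_e\bar\gamma_{e'}$ is independent of the choices and locally constant in $(e,e')$. It is therefore constant on each component of $\mathcal E\times_M\mathcal E$.*

**5.1. The nerve.** Consider the flags $A_0\subsetneq\dots\subsetneq A_j$ of non-empty subsets of a fibre $\mathcal E_x$. As $x$ varies, they form a manifold locally diffeomorphic to $M$. Let $Y$ be the $\Delta$-complex whose $j$-simplices are the components of this manifold.

A probability measure $\mu$ on $\mathcal E_x$ is uniquely a convex combination, with positive coefficients, of the uniform measures on the sets of a flag. So it determines a point $y(x,\mu)\in Y$. This point is piecewise linear in $\mu$, and it does not change when $\mu$ is transported along the sheets of $\mathcal E$. A continuous compactly supported function $\mu\ge0$ on $\mathcal E$, with sum $1$ on each fibre, gives a continuous map $y_\mu:M\to Y$. All these maps are homotopic.

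**Lemma 6.** *There is $z\in H^n(Y;\mathbb Q)$ with $\langle y_\mu^*z,[M]\rangle=1$.*

**Proof.** Take a fine triangulation of $M$ with ordered vertices. For each vertex, add to $\mathcal E$ a small convex ball containing its closed star. Using minimizing segments from the centers of these balls, $(*)$ remains true. It suffices to prove the lemma for the enlarged $\mathcal E$ and then restrict $z$.

Let $X$ be the $\Delta$-complex whose $j$-simplices are the components of the $(j+1)$-fold fibre product of $\mathcal E$ over $M$. It contains the triangulation of $M$. Send each vertex of $X$ to the corresponding center. Send each edge not in $M$ to $\gamma_e\bar\gamma_{e'}$, for some $(e,e')$ in that component. By $(*)$, the boundary of a 2-simplex goes to a loop
$$w\sim_C\gamma_{e_0}\bar\gamma_{e_1}\gamma_{e_1}\bar\gamma_{e_2}\gamma_{e_2}\bar\gamma_{e_0}\sim_C1 .$$
By Proposition 3 there is a cocycle $\omega(e_0,\dots,e_n)$ on $X$ with value $1$ on $[M]$.

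Let $z(A_0,\dots,A_n)$ be the average of $\omega$ over $A_0\times\dots\times A_n$. This is a cocycle on $Y$. Take for $\mu$ the barycentric coordinates of the triangulation, so that $y_\mu$ is the inclusion of the barycentric subdivision. Then $\langle y_\mu^*z,[M]\rangle$ is an average over all choices of one vertex in each simplex of $M$. Each choice is a simplicial approximation of the identity and contributes $1$. QED.

**5.2. Spinors.** We do not assume that $M$ is spin; the absence of short closed geodesics provides a substitute. The space of loops of length at most $L$ deforms to the constant loops. Hence the holonomy of such a loop $w$ has a unique lift $h(w)\in\mathrm{Spin}(T_{w(0)}M)$ which is continuous along free homotopies in this space and equals $1$ on constant loops. For the loops considered below, $h(ww')=h(w')h(w)$ whenever one of $w,w'$ is $\sim_C1$. This follows by continuity along its contraction.

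Fix an oriented frame at each center $p$, and let $\Sigma$ be the complex spinor module of $\mathbb R^n$. For $e\in T_p$, let $S_e$ consist of the pairs $(\gamma_e,\xi)$, $\xi\in\Sigma$, with the identifications
$$(\gamma_e,\xi)=(\gamma_e',\,h(\gamma_e\bar\gamma_e')\xi).$$
These are consistent by (b). They define a spin structure on $\mathcal E$, with spinor bundle $S$. For $e,e'$ in the same fibre of $T_p$, the formula
$$\tau_{ee'}(\gamma_e,\xi)=(\gamma_{e'},\,h(\gamma_e\bar\gamma_{e'})\xi)$$
defines a parallel Clifford-linear isomorphism $S_e\to S_{e'}$, and $\tau_{ee}=1$.

Let $\Delta$ be a simplex of $Y$, represented by a flag in $\mathcal E_x$ with largest set $A$. Transport around a loop in the component $\Delta$ permutes $A$ and acts on $\bigoplus_{e\in A}S_e$. Compose it with either lift to $\mathrm{Spin}(T_xM)$ of the inverse holonomy. The resulting Clifford-linear maps form a finite group $G_\Delta$ containing $-1$. An element $g\in G_\Delta$ acts on $S_e$ as $\chi_e(g)\,\tau_{e,ge}$, where $\chi_e(g)=\pm1$.

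**Lemma 7.** *The sign $\chi(g)=\chi_e(g)$ is independent of $e\in A$. It is a class function on $G_\Delta$, with $\chi(1)=1$ and $\chi(-g)=-\chi(g)$.*

**Proof.** Let $e_1,e_2\in A$ and $e_i'=ge_i$. Put
$$\alpha=\gamma_{e_1}\bar\gamma_{e_2},\qquad\alpha'=\gamma_{e_1'}\bar\gamma_{e_2'},\qquad w_i=\gamma_{e_i}\bar\gamma_{e_i'} .$$
A lift $u\in\mathrm{Spin}(n)$ of the parallel transport along $\alpha$ defines an isomorphism $\phi:S_{e_1}\to S_{e_2}$. Transport $\phi$ around the loop that defines $g$. By $(*)$, this deforms $\alpha$ to $\alpha'$ through paths of length less than $C$. The lift $u$ changes continuously to a lift $u'$, which defines $\phi'=g\phi g^{-1}$.

By continuity, $h(\alpha w_2\bar\alpha)=u^{-1}h(w_2)u$, and hence $h(\alpha w_2\bar\alpha')=u'^{-1}h(w_2)u$. Cancelling the backtracks in $\alpha w_2\bar\alpha'$ gives $w_1$. Therefore $u'h(w_1)=h(w_2)u$, that is, $\phi'\tau_{e_1e_1'}=\tau_{e_2e_2'}\phi$. This gives $\chi_{e_1}(g)=\chi_{e_2}(g)$.

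Since $\tau$ is parallel, $\chi_{g'e}(g'gg'^{-1})=\chi_e(g)$. The other assertions are clear. QED.

**5.3. Projections over the nerve.** Let $Y_0\subset Y$ consist of the simplices represented by flags in the compact set $\{d\le20\}$. It is a finite subcomplex. Let $N$ bound the cardinalities of the fibres of $\mathcal E$. For $A\subset\mathcal E_x$ put
$$W(A)=\bigoplus_{(e_1,\dots,e_N)\in A^N}S_{e_1}\ \subset\ W(\mathcal E_x).$$

Consider fields that assign to each $(x,\mu)$ with $y(x,\mu)\in Y_0$ a Clifford-linear endomorphism of $W(\operatorname{supp}\mu)$, extended by zero to $W(\mathcal E_x)$. We require them to be continuous in $\mu$, and parallel when $\mu$ is transported along the sheets. They form a $C^*$-algebra $\mathfrak A$.

The fields that are smooth on each closed simplex are dense and closed under holomorphic functional calculus. So every class in $K_0(\mathfrak A)$ has the form $[P]-[P_\infty]$. Here $P_\infty$ is a constant $q\times q$ projection matrix, and $P$ is a projection such that the entries of $P-P_\infty$ are fields of this kind. In particular, $P(x,\mu)$ is Lipschitz in $\mu$. The forms
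$$(\dim\Sigma)^{-1}\operatorname{tr}\Big(P\exp\big(\tfrac{i}{2\pi}P\,dP\,dP\big)-P_\infty\Big)\tag{4}$$
on the simplices define a class $\mathrm{ch}\,P\in H^{even}(Y_0;\mathbb C)$.

**Lemma 8.** *The classes $\mathrm{ch}\,P$ span $H^{even}(Y_0;\mathbb C)$.*

**Proof.** We use the delocalized Chern character (cf. [BC]). Let $\mathcal R(\Delta)$ be the space of complex class functions on $G_\Delta$ satisfying $f(-g)=-f(g)$. A face $\Delta'$ of $\Delta$ gives a homomorphism $G_\Delta\to G_{\Delta'}$, defined up to conjugacy. So $\mathcal R$ is a system of coefficients on $Y_0$. Insert $g\in G_\Delta$ under the trace in (4) and integrate over $\Delta$. By Stokes' formula this defines a map
$$K_0(\mathfrak A)\otimes\mathbb C\longrightarrow H^{even}(Y_0;\mathcal R).\tag{5}$$
The same formula applies to pairs of subcomplexes and to their products with $\mathbb R^i$. It is compatible with the long exact sequences and with Bott periodicity.

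The algebra corresponding to one open simplex $\Delta$ is $C_0(\operatorname{int}\Delta)$ tensored with the commutant of $G_\Delta$ in the Clifford-linear endomorphisms of $W(A)$. By Lemma 7, an element of $G_\Delta$ is determined up to sign by its action on $A$. So $G_\Delta/\pm1$ acts freely on the orbit of a tuple that lists all of $A$. Consequently $W(A)$ contains every irreducible representation of $G_\Delta$ in which $-1$ acts as $-1$, and characters identify the complexified $K_0$ of the commutant with $\mathcal R(\Delta)$.

By Bott periodicity, (5) is an isomorphism for each open simplex and its products with $\mathbb R^i$. By the five lemma, it is an isomorphism for $Y_0$.

Evaluation at $g=1$ maps $\mathcal R$ to the constant system $\mathbb C$ and turns (5) into $\mathrm{ch}$. By Lemma 7, multiplication by $\chi$ is a right inverse of this evaluation. QED.

By Lemmas 6 and 8 we can fix $P$ such that, for $\mu$ supported in $\{d\le20\}$,

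$$\langle\hat A(M)\cup y_\mu^*\,\mathrm{ch}\,P,\,[M]\rangle\ne0.\tag{6}$$

## 6. Proofs of Theorems 1 and 2.

**Proof of Theorem 1.** Pass to the orientation cover if necessary, and multiply by a long circle if $n$ is odd. After rescaling, it suffices to prove the following: under the assumptions of Section 5, if $\mathrm{Scal}\ge4\kappa^2$ with $\kappa>0$, then $\kappa\le C(n)$.

Formula (6) gives a non-zero index, but we have no control of the derivatives of $P$. We shall evaluate $P$ at the empirical measure of many points of $\mathcal E_x$. Such a measure is transported along the sheets, so the resulting projection is parallel.

**6.1. A unit vector.** Put $\lambda(e)=1/m_p$ for $e\in T_p$. By the Bishop–Gromov inequality, at most $C$ centers lie within distance $200$ of any $x\in M$. At least one lies within distance $1$. So (c) and (d) give
$$\sum_{e\in\mathcal E_x}\lambda(e)\le C,\qquad\sum_{e\in\mathcal E_x,\ d(e)\le3}\lambda(e)\ge1 .$$
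Let $\psi$ be the function $\sqrt{\lambda}\,\max(4-d,0)$, normalized so that $\sum\psi(e)^2=1$ on each fibre. It is Lipschitz and supported in $\{d\le4\}$, and $\sum_{e\in\mathcal E_x}|\nabla\psi(e)|^2\le C$.

**6.2. Two bundles.** Let $A_x=\mathcal E_x\cap\{d\le20\}$ and $V_x=\ell^2(A_x)$. The dimensions of $V_x$ and $W(A_x)$ vary with $x$, so we embed them in bundles.

Cover $M$ by small balls, over each of which $\{d\le21\}$ is contained in finitely many disjoint sheets. Take a subordinate smooth partition of unity $\sum\rho_i^2=1$. Let $\hat V$ be the trivial bundle with one basis vector for each ball and each sheet over it. Send $e\in\mathcal E_x$ to $\sum_i\rho_i(x)v_{i,e}$, where $v_{i,e}$ is the basis vector of the sheet through $e$ over the $i$-th ball. This embeds $V_x$ isometrically in $\hat V_x$. Locally there are unitary connections making the sections $e$ parallel on $\{d\le20\}$. Patch them by a partition of unity.

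Locally $S$ is a Clifford submodule of $\Lambda^*TM\otimes\mathbb C$. So the same construction embeds $W(A_x)\otimes\mathbb C^q$ in a Clifford module $\hat W\otimes\mathbb C^q$ over $M$. It has a Clifford connection which restricts to the spin connection on each summand $S_e$. Extend $P(x,\mu)$ by $P_\infty$ to the rest of this module.

Write $\operatorname{ind}$ for the index of the Dirac operator of a Clifford module, graded by the volume element. For a Clifford-linear self-adjoint endomorphism that is invertible or is a projection, $\operatorname{ind}$ refers to its positive subbundle.

Locally, $P(x,\psi^2)$ and $P_\infty$ differ only on a parallel sum of spinor bundles. So the difference of their relative Chern characters is represented by the pullback of (4). (For this computation one may replace $\psi^2$ by a piecewise linear approximation.) The index theorem for Clifford modules ([BGV], Chapter 4) and (6) give

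$$\operatorname{ind}P(x,\psi^2)\ne\operatorname{ind}P_\infty.\tag{7}$$

**6.3. An operator with bounded derivative.** Let $U_x=(V_x\oplus\mathbb C)\oplus V_x$, with the first summand even and the second odd. Let $b$ be the odd self-adjoint operator whose part from even to odd is
$$(v,t)\longmapsto v-\langle v,\psi\rangle\psi+t\psi .$$
Then $b^2$ is the projection onto the orthogonal complement of the even vector $\psi$. If $\psi(e)=0$, then $b$ exchanges the two copies of $e$.

Take a large integer $k$. Let $\epsilon$ be the grading of the graded tensor power $U_x^{\otimes k}$, and let $b_1,\dots,b_k$ be the anticommuting copies of $b$. We call a standard basis vector of $U_x^{\otimes k}$ a *configuration* of $k$ *particles*. Each particle either sits at a point of $A_x$ or is *idle*, meaning that it lies in the summand $\mathbb C$. Let $\nu$ be the fraction of idle particles. Functions of configurations are regarded as diagonal operators.

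We must keep the particles away from the ends of the sheets. Let $\zeta$ be the 1-Lipschitz function equal to $0$ on $[0,11]$ and to $1$ on $[12,\infty)$. Given a configuration, assign each $y\in\mathcal E_x$ to the first particle that sees it, if there is one. Define $\beta_j\ge0$ and $\beta\ge0$ by
$$\beta_j^2=\sum_{y\text{ assigned to }j}\lambda(y)\,\zeta(d(y))^2,\qquad\beta^2=\sum_j\beta_j^2 .$$
Property (d) has three consequences.

1. If some particle has $d\ge18$, then $\beta\ge1$.
2. If the $j$-th particle is idle or has $d\le5$, then $\beta_j=0$, and this particle does not influence any $\beta_i$. Hence the $\beta_i$ commute with all the $b_j$, and $\beta_jb_j^2=\beta_j$.
3. The assignment is locally constant in $x$. Hence $\sum_j|\nabla\beta_j|^2\le\sum_y\lambda(y)\le C$.

Put $H=\sum_j(k^{-1/2}+\beta_j)\,b_j$. Then
$$H^2=\sum_j(k^{-1/2}+\beta_j)^2b_j^2\ \ge\ \frac1k\sum_jb_j^2+\beta^2\ \ge\ \nu+\beta^2,\tag{8}$$
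and $\nu$ and $\beta$ commute with $H^2$. The kernel of $H$ is spanned by $\psi^{\otimes k}$, and $H^2\ge1/k$ on its complement.

On any fixed collection of sheets containing the support of $\psi$,
$$\nabla H=k^{-1/2}\sum_j\nabla b_j+\sum_j(\nabla\beta_j)\,b_j .$$
In each direction, the terms within each sum anticommute, so the square of the sum is the sum of their squares. Therefore $\|\nabla H\|\le C$, *independently of $k$*.

Fix a smooth odd function $\varphi$ equal to $\pi$ on $[\frac12,\infty)$, and put
$$J=\epsilon\cos\varphi(H)+\sin\varphi(H).$$
This is a self-adjoint involution, equal to $-\epsilon$ where $|H|\ge\frac12$. By (8), $J+\epsilon$ is supported on the span of the configurations with $\nu\le\frac14$ and $\beta\le\frac12$. Call these configurations *good*. Their non-idle particles have $d<18$.

Thus near any $x_0$ the operator $J+\epsilon$ can be computed using only the sheets through the points of $\mathcal E_{x_0}$ with $d\le19$. Extended by zero, it is a Lipschitz endomorphism of $\hat U^{\otimes k}$, where $\hat U=(\hat V\oplus\mathbb C)\oplus\hat V$. The functions $1+\cos\varphi$ and $\sin\varphi$ are smooth and compactly supported. Writing them as Fourier integrals, we get $\|\nabla J\|\le C$.

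**6.4. Inserting $P$.** Consider the Clifford module $\mathcal H=\hat U^{\otimes k}\otimes\hat W\otimes\mathbb C^q$. For a configuration with $\nu\le\frac12$, let $\mu$ be the empirical probability measure of its non-idle particles. For $t\in[0,1]$, let $P_t$ act over this configuration as $P(x,(1-t)\mu+t\psi^2)$. On the orthogonal complement of these configurations let $P_t=P_\infty$. For $t\in[0,1]\cup\{\infty\}$ put
$$R_t=-\epsilon+P_t(J+\epsilon)P_t=P_tJP_t-\epsilon(1-P_t).$$
Only the values of $P_t$ on good configurations enter, so $R_t$ is a Lipschitz endomorphism of $\mathcal H$.

We claim that $\|[J,P_t]\|\to0$ as $k\to\infty$, uniformly in $x$ and $t$. Multiply $P_t$ by a fixed Lipschitz function of $\nu$, equal to $1$ for $\nu\le\frac14$ and to $0$ for $\nu\ge\frac12$. Call the result $P_t'$. Then $[J,P_t]=[J,P_t']$.

Changing one particle changes $P'_t$ by $O(1/k)$, with a constant depending on $M$ and $P$. So $[b_j,P_t']=O(1/k)$. The operators $\beta_jb_j$ move no particle and commute with $P_t'$. Hence $[H,P_t']=O(k^{-1/2})$, and the claim follows from the same Fourier integrals.

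Fix $k$ so large that $R_t^2\ge\frac14$ for all $t$. Then $\operatorname{ind}R_0=\operatorname{ind}R_1$, and
$$R_1=-\epsilon+(J+\epsilon)\otimes P(x,\psi^2).$$
Replace $H$ by $vH$ and let $v$ increase from $1$ to $\sqrt k$. The operator $R_1$ remains an involution, and $J+\epsilon$ becomes twice the projection onto $\psi^{\otimes k}$. Therefore $\operatorname{ind}R_1=\operatorname{ind}(-\epsilon)+\operatorname{ind}P(x,\psi^2)$. In the same way, $\operatorname{ind}R_\infty=\operatorname{ind}(-\epsilon)+\operatorname{ind}P_\infty$. By (7),

$$\operatorname{ind}R_0\ne\operatorname{ind}R_\infty.\tag{9}$$

On the other hand, $P_0$ is parallel over the good configurations. So $\nabla R_t=P_t(\nabla J)P_t$ for $t=0,\infty$. The projections $\Pi_0,\Pi_\infty$ onto the positive subbundles of $R_0,R_\infty$ therefore satisfy $\|\nabla\Pi_t\|\le C$.

**6.5. The Dirac estimate.** Let $\theta_1$ be the 2-Lipschitz function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $\theta_2$ be the 1-Lipschitz function equal to $1$ on $[0,18]$ and to $0$ on $[19,\infty)$. On the summand of $\mathcal H$ given by a configuration and a tuple $(e_1,\dots,e_N)$, put
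$$\theta=\theta_1(\beta)\,\theta_2\big(\max_id(e_i)\big).$$
On the complement of these summands put $\theta=0$.

Then $\|\nabla\theta\|\le C$, and the twisting curvature of $\mathcal H$ vanishes on the range of $\theta$. Moreover, $\theta$ commutes with $R_0$ and $R_\infty$, and $(1-\theta)(R_0-R_\infty)=0$. Consequently $(1-\theta)\Pi_0=(1-\theta)\Pi_\infty$.

Let $D$ be the Dirac operator of $\mathcal H$. The Lichnerowicz formula, applied to $\theta\xi$, gives
$$\|D\xi\|\ge\|\theta D\xi\|\ge\|D\theta\xi\|-C\|\xi\|\ge\kappa\|\theta\xi\|-C\|\xi\| .$$
On $\mathcal H\oplus\mathcal H$, with the volume grading reversed on the second summand, consider the odd operator
$$\mathcal D=\begin{pmatrix}D&\kappa(1-\theta)\\ \kappa(1-\theta)&-D\end{pmatrix}.$$
The off-diagonal entries of its square are $\pm\kappa[D,\theta]$. Hence
$$\|\mathcal D\xi\|^2\ge\kappa^2\|\theta\xi\|^2+\kappa^2\|(1-\theta)\xi\|^2-C\kappa\|\xi\|^2\ge\Big(\frac{\kappa^2}2-C\kappa\Big)\|\xi\|^2 .$$

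The projection $\Pi=\Pi_0\oplus\Pi_\infty$ commutes with the off-diagonal part of $\mathcal D$, so $\|[\mathcal D,\Pi]\|\le C$. This bound persists, with a larger $C$, when $\Pi$ is replaced by a sufficiently close smoothing. For $\xi$ in the range of $\Pi$,
$$\|\Pi\mathcal D\xi\|\ge\|\mathcal D\xi\|-C\|\xi\| .$$

If $\kappa>C(n)$, then $\Pi\mathcal D\Pi$ has no kernel on the range of $\Pi$, so its index is zero. But it differs from the Dirac operator of this range by a bounded odd term, so its index is $\operatorname{ind}R_0-\operatorname{ind}R_\infty$. This contradicts (9). QED.

**Proof of Theorem 2.** Let $\rho=FillRad\,M$ and $s>F(7\rho)$, and let $\delta>0$ be small. The fundamental cycle of a smooth triangulation of $M$ bounds a singular chain in the $(\rho+\delta)$-neighborhood of $M$ in $L^\infty(M)$. Subdivide until all simplices have diameter less than $\delta$ and the simplices of $M$ are $\delta$-Lipschitz. The simplices of the chain and their faces form a $\Delta$-complex $X\supset M$ in which $[M]=0$.

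Send each vertex of $X$ to a nearest point of $M$, and each edge not in $M$ to a minimizing geodesic. The edges go to paths of length at most $2\rho+3\delta$. So the boundary of each 2-simplex goes to a loop $w$ of length at most $7\rho$, and $w\sim_s1$. Proposition 3 gives $l(M)\le c(n)s$.

For the second assertion we may pass to the orientation cover, since closed geodesics and locally minimizing loops project to curves of the same kind. Suppose that no non-constant loop of length at most $7\rho$ is a local minimum of length among loops with its base point. Let $|w|\le7\rho<s$. A shortest loop in the $\sim_s$-class of $w$ is a local minimum, so it is constant. Hence $F(7\rho)=7\rho$, and Theorem A completes the proof. QED.
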